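\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Formally trivial families of Legendrian knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every finite connected complex $X$ we construct a Legendrian knot type
$\mathscr L$ in the standard contact $\R^3$ and a map $X\to\mathscr L$ that is
injective on all homotopy groups, but null-homotopic through formal Legendrian
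knots. In particular, for a suitable $\mathscr L$, the kernel of the map from
$\pi_1(\mathscr L)$ to the fundamental group of the smooth knot type, which
K\'alm\'an showed can be nontrivial, contains every finitely presented group.
The result also gives non-contractible, formally contractible spheres of
Legendrian knots in every dimension, answering a question of Fern\'andez and Min.
\end{abstract}

\section{Introduction}

Throughout, $\R^3$ carries the contact structure $\xi=\ker(dz-y\,dx)$ and is
viewed as the complement of a point in the standard contact $S^3$. We use fronts
and the language of convex surfaces freely; contact homology is not needed.
Knots are oriented, contact embeddings preserve coorientations, and spaces of
maps have the $C^\infty$ topology. A \emph{Legendrian knot type} $\mathscr L$ is
a path component of the space of Legendrian embeddings $S^1\to\R^3$. A
\emph{formal Legendrian knot} is a smooth embedding together with a homotopy,
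through nowhere zero vector fields along it, from its velocity to a section of
$\xi$. The inclusion of $\mathscr L$ in its smooth knot type $\mathscr K$
factors through a component $\mathscr F$ of the space of formal Legendrian knots:
\[\mathscr L\longrightarrow\mathscr F\longrightarrow\mathscr K.\]

K\'alm\'an \cite{Ka} computed the order of the contact homology monodromy of a
loop of Legendrian torus knots, and deduced that
$\pi_1(\mathscr L)\to\pi_1(\mathscr K)$ need not be injective. This is now known
to happen in every smooth knot type \cite{FMP2}, and there are loops of links
whose monodromy has infinite order \cite{CG,CN}. However, Fern\'andez,
Mart\'inez-Aguinaga and Presas \cite{FMP1} proved that K\'alm\'an's loops are
already nontrivial in $\mathscr F$. So are the loops of \cite{FMP2} and, by
\cite{FM}, those of \cite{CG}. Fern\'andez and Min \cite[Question 1.1]{FM} ask
whether, for $k\ge1$, some non-contractible $k$-sphere of Legendrian embeddings
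in a contact $3$-manifold is formally contractible. To our knowledge no example
was known for any $k$. The existing results point the other way: there is no
such sphere for unknots with $tb+|r|=-1$ \cite{FMP3}, nor for algebraic links
with maximal $tb$ \cite{FM}. (For the companion question of surjectivity, see
\cite{MA}.) Our aim is Theorem \ref{thm:main}, which says that such families
exist and can have the shape of any finite complex.

The proof runs as follows. The $(-9,5)$ torus knot has two Legendrian
representatives with maximal $tb$, and they have a common stabilization. This
provides a switch with two positions. Section \ref{sec:known} collects this and
the other known facts that we need. In section \ref{sec:helix}, we describe a
model in which stabilizations of one sign can be redistributed along a knot by
a convex choice of parameters. In section \ref{sec:link}, we run a link through
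one switch for each vertex of $X$. In section \ref{sec:family}, we turn the link
into a family of knots $g\colon X\to\mathscr L$, which visibly extends over a
cube as a formal family. Section \ref{sec:signs} explains how to read the
position of a switch from an arbitrary Legendrian knot of the given type. In
section \ref{sec:inj}, the slice--Bennequin inequality shows that these
positions define a map to a punctured cube complex, in which $X$ survives.
Together these steps give:

\begin{theorem}\label{thm:main}
For every finite connected CW complex $X$ there are a Legendrian knot type
$\mathscr L$ and a map $g\colon X\to\mathscr L$ such that
\begin{enumerate}
\item[(1)] $g$ is null-homotopic as a map to $\mathscr F$, and hence as a map to
$\mathscr K$;
\item[(2)] $g_*\colon\pi_k(X)\to\pi_k(\mathscr L)$ is injective for every $k\ge1$.
\end{enumerate}
Statement (2) remains true if the knots are allowed to move in $S^3$, and also if
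their parametrizations are forgotten.
\end{theorem}

By Higman's theorem \cite{Hi}, there is a finitely presented group containing
all finitely presented groups. Let $X$ be the wedge of its presentation complex
with $S^2$. The universal cover of $X$ retracts onto an infinite wedge of
$2$-spheres, whose $k$-th homotopy group has infinite rank for each $k\ge2$ by
the Hilton--Milnor theorem. Hence:

\begin{corollary}
There is a single Legendrian knot type $\mathscr L$ such that the kernel of
$\pi_1(\mathscr L)\to\pi_1(\mathscr F)$ contains every finitely presented group,
and the kernel of $\pi_k(\mathscr L)\to\pi_k(\mathscr F)$ has infinite rank for
every $k\ge2$. In particular, $\mathscr L$ contains formally contractible loops
of every finite order and of infinite order.
\end{corollary}

Our knots are satellites tailored to $X$. We do not determine the full homotopy
type of $\mathscr L$, nor which smooth knot types carry such families.

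Several ingredients have earlier sources. Etnyre and Honda \cite{EH2} used the
several maximal representatives of negative torus knots to distinguish
individual Legendrian knots, and their uniform thickness theorem \cite{EH3} is
essential here. The helices of section \ref{sec:helix} are a variable-pitch
version of the Legendrian approximations of a transverse knot \cite{EH1}.
Restricting the framings of doubled knots by the slice--Bennequin inequality is
an idea of Rudolph \cite{Ru}. The use of a punctured cube complex is in the
spirit of Bestvina and Brady \cite{BB}.

\section{Known results}\label{sec:known}

The stabilization $S_\pm$ lowers $tb$ by $1$ and changes $r$ by $\pm1$. On a
front oriented from left to right, $S_+$ adds a downward zigzag. We need the
following facts.

\medskip\noindent\textbf{(F1)} Every Legendrian knot satisfies
$tb+|r|\le2g_4-1$, where $g_4$ is the smooth slice genus \cite{Ru}. Legendrian
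unknots are determined by $tb$ and $r$ \cite{EF}. A \emph{long} knot is one that
agrees with the $x$-axis outside a compact set. Closing up gives a bijection
between long Legendrian knots, up to compactly supported Legendrian isotopy, and
Legendrian knot types \cite{FT}.

\medskip\noindent\textbf{(F2)} A parametrization of a Legendrian link extends to
a contact embedding of a neighborhood of the zero section in one copy of
$J^1S^1$ for each component. We call such an embedding a \emph{chart}. Germs of
charts are unique up to contact isotopy, and existence and uniqueness also hold
relative to closed subarcs. Legendrian and contact isotopies extend to ambient
contact isotopies, supported near the part that moves. See
\cite[sections 2.5, 2.6]{Ge}. By the uniqueness of tight contact structures on
the ball \cite{El}, a contact embedding of a closed ball $B\subset S^3$ into
$S^3$ extends to a contactomorphism of $S^3$.

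\medskip\noindent\textbf{(F3)} On the boundary of a solid torus in $S^3$, we
measure slopes so that the $k$-framed longitude has slope $k$. Solid tori
$V\subset\inte V'$ are \emph{concentric} if they have a common core. A
\emph{standard neighborhood} of a Legendrian knot $\Lambda$ is a solid torus
with core $\Lambda$ whose boundary is convex with two dividing curves of slope
$tb(\Lambda)$. Honda's classification \cite{Ho} gives the following.
\begin{itemize}
\item A solid torus whose boundary is convex with two dividing curves of integer
slope is a standard neighborhood. It can be contact embedded, core to core, as
a neighborhood of any other Legendrian knot.
\item A solid torus with convex boundary of dividing slope $q$ contains a
Legendrian core with $tb=k$ for every integer $k\le q$.
\item If $V\subset V'$ are concentric with convex boundaries of dividing slopes
$q<q'$, then every rational slope in $(q,q')$ is the dividing slope of a convex
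torus with two dividing curves that lies between them and is parallel to them.
\end{itemize}

\noindent\textbf{(F4)} Let $P$ be the $(-9,5)$ torus knot. By \cite{EH1}, its
Legendrian representatives are determined by $tb$ and $r$, and exactly two of
them, $P_+$ and $P_-$, have the maximal value $tb=-45$. They have
$r(P_\pm)=\pm4$. Thus
\[M:=S_-^4(P_+)=S_+^4(P_-)\quad\text{has}\quad tb(M)=-49,\quad r(M)=0.\]
By \cite[Theorem 1.2]{EH3}, $P$ is uniformly thick: every solid torus in $S^3$
with core of type $P$ can be thickened to a standard neighborhood of a
Legendrian knot of type $P_+$ or $P_-$.

\medskip\noindent\textbf{(F5)} Restricting diffeomorphisms of $S^3$ to a compact
submanifold is a fibration \cite{Pa}. The group of diffeomorphisms of a knot
exterior that fix the boundary has contractible components \cite{Ha,Iv}. Among
nontrivial knots, only torus knots have a group with nontrivial center \cite{BZ}.

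\medskip
We record a standard consequence of (F5).

\begin{lemma}\label{lem:discrete}
Let $K\subset S^3$ be neither trivial nor a torus knot. Let $\mathscr G_K$ be the
group of orientation-preserving diffeomorphisms of $S^3$ that map the oriented
knot $K$ to itself. Then $\pi_k(\mathscr G_K)=0$ for all $k\ge1$.
\end{lemma}

\begin{proof}
Restrict diffeomorphisms to a closed tubular neighborhood $U$ of $K$. The fiber
of this fibration has contractible components. By the uniqueness of tubular
neighborhoods, each component of the base is homotopy equivalent to the
$2$-torus of rotations of $U$. Hence $\pi_k(\mathscr G_K)=0$ for $k\ge2$, and
$\pi_1(\mathscr G_K)$ injects into
$\pi_1(\partial U)\subset\pi_1(S^3\setminus K)$. This injection sends a loop of
diffeomorphisms to the track of a point of $\partial U$. Such a track is central
in $\pi_1(S^3\setminus K)$, so it is trivial.
\end{proof}

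\section{Helices}\label{sec:helix}

Fix $\ell>0$. Let $J=\R/\ell\Z\times\R^2$ be the jet space, with contact form
$dz-y\,dx$ and zero section $\Lambda_0$. For $\lambda>0$, let
$\kappa_\lambda(x,y,z)=(x,\lambda y,\lambda z)$. On $\{y<2\}$ put
\[\zeta=-\frac y2-iz,\qquad w=\frac{1-\zeta}{1+\zeta},\qquad s=x-\arg(1+\zeta).\]
The coordinates $(s,w)$ identify $\{y<2\}$ with the subset $\{\re w>-1\}$ of
$\mathcal N=\R/\ell\Z\times\C$. We have $|s-x|<\pi/2$, $\Lambda_0=\{w=1\}$ and
$\{y<0\}=\{|w|<1\}$. The identities
\[1-|w|^2=\frac{4\re\zeta}{|1+\zeta|^2},\qquad
\bar w\,dw=\frac1{|1+\zeta|^2}\Big(4\re\zeta\,\frac{d\zeta}{1+\zeta}-2\,d\zeta\Big)\]
give
\[\alpha:=(1-|w|^2)\,ds+\im(\bar w\,dw)=\frac2{|1+\zeta|^2}(dz-y\,dx).\]
The form $\alpha$ is contact on all of $\mathcal N$. Write
$w=(1+a)^{-1/2}e^{i\theta}$ with $a\in(-1,\infty]$. Away from $w=0$ we then have
$\alpha=|w|^2(d\theta+a\,ds)$.

\begin{definition}
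Let $\rho\colon\R/\ell\Z\to(-1,\infty)$ be smooth. Its \emph{mass} is
$m(\rho)=\frac1{2\pi}\int\rho$, and its \emph{tube} is the solid torus
$\mathcal T_\rho=\{a\ge\rho(s)\}$. If the mass is an integer, the \emph{helix}
$H_\rho$ is the closed Legendrian curve
\[a=\rho(s),\qquad\theta=-\int_0^s\rho.\]
\end{definition}

For example, $H_0=\Lambda_0$. Rotating a helix in the $\theta$ direction gives
disjoint Legendrian push-offs of it.

\begin{lemma}\label{lem:inv}
Let $\Omega\subset\mathcal N$ be a solid torus whose slices $\{s=\mathrm{const}\}$
are convex, and let $E\colon\Omega\to S^3$ be a contact embedding. For helices
$H_\rho\subset\Omega$, the numbers $tb(EH_\rho)+m(\rho)$ and
$r(EH_\rho)+m(\rho)$ do not depend on $\rho$.
\end{lemma}

\begin{proof}
Helices are graphs over $s$. Linear interpolation in $w$ is a smooth isotopy
between any two of them, and it preserves the framing given by a constant
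vector in $\C$. The contact framing of $H_\rho$ is given by $\partial_\theta$,
that is by the vector $iw$, which turns $-m(\rho)$ times.

The complex $1$-form $dw-iw\,ds$ is an orientation-preserving trivialization of
$\ker\alpha$. On the velocity of $H_\rho$ it takes the value
\[-w\Big(\frac{\rho'}{2(1+\rho)}+i(1+\rho)\Big).\]
The bracket stays in the upper half-plane, so this value also turns $-m(\rho)$
times.
\end{proof}

Fix a smooth bump $\beta\colon\R\to[0,\frac12]$ of mass $4$, positive exactly on
an interval $(-R_0,R_0)$. The formulas above also make sense with $s\in\R$, and
the curve $a=\beta(s)$, $\theta=-\int_{-\infty}^s\beta$ lies in
$\{\re w>-1\}\subset\R^3$. It is a long unknot. By the computation in Lemma
\ref{lem:inv}, its invariants $tb$ and $r$ are both $4$ less than those of the
$x$-axis. By (F1), a compactly supported Legendrian isotopy takes it to the
$x$-axis with four negative zigzags. Fix $R>R_0+2$ such that this isotopy is
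supported in $\{|x|<R\}$.

Now let $L$ be a Legendrian link, with each component parametrized by
$\R/\ell\Z$, and let $F$ be a chart for $L$. We take one copy of the model for
each component and keep the same notation for their disjoint union. Put
$\epsilon=2\pi/\ell$, so that the constant function $\epsilon$ has mass $1$. For
small $\lambda$ we have the contact embedding
\[E=F\kappa_\lambda\colon\mathcal T_\epsilon\to\R^3.\]

\begin{definition}
Let $W$ be an open set such that $L\cap W$ is a finite union of open arcs, and
select some of these arcs. We say that $L$ \emph{destabilizes in $W$} along the
selected arcs if there is a Legendrian link $L'$, equal to $L$ outside a compact
subset of $W$, with the following property. Adding four negative zigzags to each
of the corresponding arcs of $L'\cap W$ gives a link that is Legendrian isotopic
to $L$, with compact support in $W$.
\end{definition}

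The next proposition converts a destabilization into extra room for helices.

\begin{proposition}\label{pro:fat}
Suppose that $L$ destabilizes in $W$ along arcs whose parameter intervals are
longer than $2R$ and do not contain $0$. Let $b$ be the sum of the translates of
$\beta$ centered in these intervals. For all sufficiently small $\lambda$, the
map $E$ extends to a contact embedding of $\mathcal T_{\epsilon-b}$ that sends
$\mathcal T_{\epsilon-b}\setminus\mathcal T_\epsilon$ into $W$.
\end{proposition}

\begin{proof}
Define
\[h(s,a,\theta)=\Big(s,\ a+b(s),\ \theta-\int_0^sb\Big).\]
This multiplies $w$ by $(1+b|w|^2)^{-1/2}e^{-i\int b}$, so it is smooth across
$w=0$, and it preserves $d\theta+a\,ds$. Thus $h$ is a contact embedding of
$\mathcal N$ in itself. It takes $\Lambda_0$ to $H_b$ and
$\mathcal T_{\epsilon-b}$ onto $\mathcal T_\epsilon$. Let $A\subset J$ be the set
of points whose $x$-coordinate is within $R$ of the center of one of the bumps.
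Then $h$ is the identity outside $A$.

Let $\mathcal C$ be the union of $\Lambda_0$ and all
$\kappa_\nu(\mathcal T_\epsilon)$ with $0<\nu\le1$. This set is compact, and
$\mathcal C\setminus\Lambda_0\subset\{|w|<1\}$. Since $h$ maps $\{|w|<1\}$ into
itself and $H_b\subset\{\re w>-1\}$, the set $h(\mathcal C)$ is a compact subset
of $J$.

Choose a chart $G$ for $L'$ that agrees with $F$ except over compact subarcs in
$W$. Fix $\mu$ so small that, for all $\nu\le\mu$, the map $G\kappa_\nu$ is
defined near $h(\mathcal C)$ and sends $A\cap h(\mathcal C)$ into $W$. By the
choice of $R$, we may also assume that $G\kappa_\mu(H_b)$ is isotopic in $W$ to
$L'$ with the zigzags added, and hence to $L$. Now $G\kappa_\mu h\kappa_\mu^{-1}$
is a chart for this link, and it agrees with $F$ except over compact subarcs in
$W$. By (F2), after composing $G$ with a contact isotopy compactly supported in
$W$, we may assume that
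\[G\kappa_\mu h\kappa_\mu^{-1}=F\quad\text{near }\Lambda_0.\]

For small $\lambda<\mu$, consider the contact embeddings
\[e_\nu=G\kappa_\nu h\kappa_{\lambda/\nu}\colon\mathcal T_\epsilon\to\R^3,
\qquad\lambda\le\nu\le\mu.\]
We have $e_\mu=F\kappa_\lambda=E$ and $e_\lambda=G\kappa_\lambda h$. Outside $A$,
all $e_\nu$ equal $G\kappa_\lambda$, and they all send $A\cap\mathcal T_\epsilon$
into $W$. Isotopy extension gives a contactomorphism $\psi$, compactly supported
in $W$, with $E=\psi G\kappa_\lambda h$ on $\mathcal T_\epsilon$. The right-hand
side is a contact embedding of $\mathcal T_{\epsilon-b}$. The added points lie
over the support of $b$, so they are mapped into $W$.
\end{proof}

\section{A link with switches}\label{sec:link}

The \emph{$k$-copy} of a Legendrian curve consists of $k$ nearby vertical
translates of its front. We begin with a local identity; closely related ones
appear in \cite{EV,DET}.

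\begin{lemma}\label{lem:twist}
The $k$-copy of $m$ zigzags of one sign, followed by $m$ positive full twists,
is Legendrian isotopic, with compact support, to $k$ horizontal strands that each
carry $m$ zigzags of that sign.
\end{lemma}

\begin{proof}
The symmetry $(x,y,z)\mapsto(x,-y,-z)$ preserves the positive full twist up to
braid relations, so we may assume that the zigzags go downward. Let $\mathsf D$
be the front in which the top strand turns back at a right cusp, descends across
the other $k-1$ strands, and resumes its course at a left cusp below them. Let
$\mathsf U$ be the front in which the bottom strand rises across the others to
the top. Then $\mathsf U^k$ is the full twist.

Draw a zigzag in the shape of the letter Z, and slide its $k$ translates apart
horizontally, the higher ones to the left. This turns the $k$-copy of the zigzag
into $\mathsf D^k$. Our tangle is therefore $\mathsf D^{km}\mathsf U^{km}$. In
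$\mathsf{DU}$, the left cusp can be pulled up through the other strands by
Reidemeister II moves, leaving a single zigzag on the top strand. Slide this
zigzag out of the way along its strand and repeat. The strands take turns, so
each receives $m$ zigzags.
\end{proof}

We now build a switch with $k$ strands. Regard $P_\pm$ and $M$ as long knots. By
(F1) and (F4), we may position them so that the same curve $M$ is obtained from
$P_\pm$ by adding four small zigzags of sign $\mp$ inside a standard tube
$U_\pm$ around $P_\pm$. Let $U_0\subset U_+\cap U_-$ be a thin tube around $M$.
Let $T\subset U_0$ be the $k$-copy of $M$ followed by four positive full twists.
Choose a ball $B$ outside which everything is straight, and put
\[Y(0)=B\setminus\inte U_0,\qquad Y(\pm1)=B\setminus\inte U_\pm,\]
with corners rounded. These are exteriors of the knot $P$. Since $M$ is a smooth
core of both $U_+$ and $U_-$, expanding $U_0$ to $U_\pm$ joins them by a path of
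embeddings $Y(u)$, $u\in[-1,1]$, all disjoint from $T$. Let $W$ be an open
rectangular box containing $B$, the twists, and the isotopies below. Orient
everything from left to right. Then:
\begin{enumerate}
\item[(a)] Each strand of $T$ is a copy of $M$ and a smooth core of $U_0$.
\item[(b)] By Lemma \ref{lem:twist}, applied inside $U_\pm$, the tangle $T$ is
isotopic in $W\setminus Y(\pm1)$ to the $k$-copy of $P_\pm$ with four zigzags of
sign $\mp$ on each strand.
\item[(c)] The solid torus $S^3\setminus\inte Y(\pm1)$ has a Legendrian core of
type $P_\pm$, namely the closure of the long knot $P_\pm$.
\end{enumerate}

Every finite connected CW complex is homotopy equivalent to a finite simplicial
complex, and barycentric subdivisions are flag. So from now on $X$ is a
connected flag simplicial complex with vertices $1,\dots,n$, where $n\ge2$. Let
$\mathcal E$ be the set of pairs $e=\{i,j\}$ that are \emph{not} edges of $X$.
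A nonempty set of vertices spans a simplex exactly when it contains no member of
$\mathcal E$.

Place boxes $W_1,\dots,W_n$ with disjoint closures side by side. For each
$c\in\{0\}\cup\mathcal E$, draw a front consisting of two disjoint graphs that
join a left cusp to a right cusp. This is an unknot with $tb=-1$ and $r=0$. For
$c=0$, the upper graph passes horizontally through all the boxes and is oriented
from left to right. For $c=\{i,j\}$, the upper graph passes horizontally through
$W_i$ and $W_j$ and is oriented from right to left. Otherwise the fronts avoid
the boxes, and they are nowhere tangent to each other. In each $W_i$, replace
the horizontal strands by a switch, with exteriors $Y_i(u)$. Call the result
\[L=L_0\cup\bigcup_{e\in\mathcal E}L_e.\]
By (a), its components are connected sums of copies of $M$, so
\begin{equation}\label{eq:L}
tb(L_0)=-48n-1,\qquad tb(L_e)=-97,\qquad r(L_0)=r(L_e)=0.
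\end{equation}
Away from the boxes, we can let the lower graph of $L_e$, or its upper graph,
oscillate across the upper graph of $L_0$. Each oscillation adds two crossings,
positive in the first case and negative in the second. We use this freedom to
arrange
\begin{equation}\label{eq:lk}
\lk(L_0,L_e)=94\quad\text{for all }e\in\mathcal E.
\end{equation}
Reversing the orientation of a strand reverses the signs of its zigzags.
Therefore (b) gives:

\begin{lemma}\label{lem:destab}
The link $L$ destabilizes in $W_i\setminus Y_i(1)$ along the arc of $L_0$. It
destabilizes in $W_i\setminus Y_i(-1)$ along the arcs of all $L_e$ with $i\in e$.
\end{lemma}

Write $Y_i=Y_i(0)$ and $V_i=S^3\setminus\inte Y_i$, and orient the core of $V_i$
by $L_0$. We will need the following smooth operation.

\begin{definition}\label{def:tau}
Let $Y_1,\dots,Y_n\subset S^3$ be knot exteriors lying in disjoint balls, with
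complementary solid tori $V_i$, and let $\tau\in\Z^n$. Remove each $Y_i$ and glue
in a solid torus in which the slope $\tau_i$ of $\partial V_i$ bounds a disc.
This re-embeds the $V_i$, one after the other, as unknotted solid tori, so the
result is again $S^3$. A link $C$ disjoint from the $Y_i$ becomes a link $C^\tau$.
\end{definition}

If knots $C$ and $C'$ wind $k_i$ and $k_i'$ times in $V_i$, then their linking
number changes by $-\sum\tau_ik_ik_i'$, and framings change likewise. By (a),
$L_0^\tau$ and $L_e^\tau$ are unknots for every $\tau$. For $e=\{i,j\}$, let
$\tau^e$ have entries $-47$ in positions $i,j$ and $-44$ elsewhere. For
$\tau=\tau^e$, the framing $-94$ of $L_e$ becomes the zero framing, and
$\lk(L_0^\tau,L_e^\tau)=0$ by \eqref{eq:lk}. So $L_0^\tau$ has a Seifert surface
disjoint from $L_e^\tau$; let $\gamma_e$ be its genus. Fix a positive integer $p$
with
\begin{equation}\label{eq:p}
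p\ge2n+\gamma_e\quad\text{for all }e\in\mathcal E,
\end{equation}
and put $N=p\,|\mathcal E|$.

\section{A formally contractible family of knots}\label{sec:family}

Let
\[Z=\big\{\,t\in[-1,1]^n\ \big|\ \{i\mid t_i>-1\}\text{ is a simplex of }X,
\text{ and some }t_i=1\,\big\}.\]
Sending $t$ to the point with barycentric coordinates proportional to $t_i+1$ is
a homeomorphism $Z\to X$. We identify $X$ with $Z$. For $t\in Z$, some $t_i$
equals $1$, and every $e\in\mathcal E$ contains an $i$ with $t_i=-1$.

Parametrize the components of $L$ by $\R/\ell\Z$, with $\ell$ large, so that
every arc $L_c\cap W_i$ has parameter length greater than $2R$ and the parameters
in $[-3,3]$ lie outside the closed boxes. Choose a bounded connected open set $O$
that contains the point with parameter $0$ on every component. We require that
$\overline O$ misses the closed boxes and meets $L$ only at parameters in
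$(-1,1)$. Take $\lambda$ so small that the following hold.
\begin{itemize}
\item Proposition \ref{pro:fat} applies to all $2n$ destabilizations in Lemma
\ref{lem:destab}.
\item $F\kappa_\lambda$ is defined on the solid torus
$\Omega=\{|w|\le2,\ \re w\ge-(1+\epsilon)^{-1/2}\}$, which contains $\Lambda_0$
and $\mathcal T_\epsilon$, and its image misses all $Y_i(u)$.
\item $F\kappa_\lambda$ sends $\Omega\cap\{x=0\}$ into $O$, and sends no point of
$\Omega$ with $s\notin[-3,3]$ into $O$.
\end{itemize}

Let $\beta_{c,i}$ be the translate of $\beta$ centered on the arc $L_c\cap W_i$,
or zero if there is no such arc. Put $\eta_0=1$, $\eta_e=-1$, and
$\chi(u)=\max\{0,2u-1\}$. For $t$ in the \emph{whole} cube $[-1,1]^n$, define
\begin{align*}
\sigma_{c,t}&=\epsilon-\sum_i\chi(\eta_ct_i)\,\beta_{c,i},\\
d_c(t)&=-3-m(\sigma_{c,t})
=4\Big(\sum_{i:\,L_c\cap W_i\ne\varnothing}\chi(\eta_ct_i)-1\Big).
\end{align*}
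If $t\in Z$, then $d_c(t)\ge0$ for all $c$.

For each $i$ with $|t_i|>\frac12$, extend $E$ using the destabilization in
$W_i\setminus Y_i(\pm1)$, where $\pm$ is the sign of $t_i$. The added parts lie
in different boxes and are disjoint from $E(\mathcal T_\epsilon)$. So these
extensions combine to a contact embedding $E_t$ of the union of the tubes
$\mathcal T_{\sigma_{c,t}}$. Its image is disjoint from the exteriors
\[Y_{i,t}=Y_i\big(\max\{-1,\min\{1,2t_i\}\}\big).\]

Choose a smooth function $\beta_*\ge0$ of mass $1$ that vanishes on $[-3,3]$.
Let $C_{c,t}$ be the image under $E_t$ of the curve
\begin{equation}\label{eq:curve}
a=\sigma_{c,t}(s)+\max\{d_c(t),0\}\,\beta_*(s),\qquad
\theta=-\int_0^s\big(\sigma_{c,t}+d_c(t)\beta_*\big).
\end{equation}
The integrand has mass $-3$, so the curve closes up. It is embedded because it
is a graph over $s$. Its velocity is never parallel to $\partial_\theta$, so
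projecting the velocity linearly along $\partial_\theta$ to the contact plane
makes it a formal Legendrian knot. All this is continuous in $t$.

For $t\in Z$, the curve \eqref{eq:curve} is a helix of mass $-3$, and the
homotopy of its velocity is constant. Apply Lemma \ref{lem:inv} first in
$\mathcal T_{\sigma_{c,t}}$, to compare it with $H_\epsilon$, and then in
$\Omega$, to compare $H_\epsilon$ with $\Lambda_0$. With \eqref{eq:L}, this gives
\begin{equation}\label{eq:C}
tb(C_{0,t})=2-48n,\qquad r(C_{0,t})=3,\qquad tb(C_{e,t})=-94\qquad(t\in Z).
\end{equation}

Next, replace each $C_{e,t}$ by $2p$ copies, obtained by rotating
\eqref{eq:curve} through fixed small angles in $\theta$, and orient the copies
alternately. Together with $C_{0,t}$ they form a link $\widehat L_t$ with $2N+1$
components. The copies come in $N$ adjacent, oppositely oriented pairs. These
pairs bound disjoint annuli that miss $C_{0,t}$ and the $Y_{i,t}$. For $t\in Z$,
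the contributions of the copies cancel in the total Thurston--Bennequin number
(the linking number of the link with its push-off) and in the total rotation
number. So these totals are $tb(C_{0,t})$ and $r(C_{0,t})$.

For $s\in[-3,3]$, the curve \eqref{eq:curve} is Legendrian and independent of
$t$. Hence $\widehat L_t\cap O$ is a fixed Legendrian tangle, and it meets every
component. By a contact isotopy compactly supported in the connected set $O$, we
can bring short arcs of any two components into a small Darboux ball, where they
appear as two cusps facing each other with compatible orientations. Replacing
the two cusps by two parallel strands is an oriented band move. It merges the
two components, raises the total $tb$ by $1$, and preserves the total $r$.
Perform $2N$ such moves, independently of $t$, to obtain a knot $K_t$. We have
proved:

\begin{proposition}\label{pro:family}
The knots $K_t$, $t\in[-1,1]^n$, form a continuous family of formal Legendrian
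knots, and $K_t$ is disjoint from all $Y_{i,t}$. For $t\in Z$, the knot $K_t$ is
Legendrian with
\begin{equation}\label{eq:K}
tb=2N+2-48n,\qquad r=3.
\end{equation}
\end{proposition}

Define $g(t)=K_t$ for $t\in Z$. Since $Z$ is connected, $g$ takes values in a
single Legendrian knot type $\mathscr L$. Since the cube is contractible,
statement (1) of Theorem \ref{thm:main} follows.

Let $K$ be the smooth knot $K_t$ at the center $t=0$ of the cube, where
$Y_{i,t}=Y_i$. It is homologous in each $V_i$ to the core. Hence $\partial Y_1$
and $\partial Y_2$ are incompressible in $S^3\setminus K$. They bound disjoint
nontrivial knot exteriors, so $K$ is a satellite knot and Lemma
\ref{lem:discrete} applies to it.

\begin{lemma}\label{lem:genus}
For every $\tau$ we have $g_4(K^\tau)\le N$. For $\tau=\tau^e$ we have
$g_4(K^\tau)\le N-2n$.
\end{lemma}

\begin{proof}
At $t=0$, the curves \eqref{eq:curve} are graphs in $\Omega$. So, up to smooth
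isotopy in the complement of the $Y_i$, the link $\widehat L_0$ consists of $L_0$
and $2p$ parallel copies of each $L_e$. The framing of the copies is constant
over the cube, so it is $-94$ by \eqref{eq:C}.

We describe surfaces in the $4$-ball by their successive radial levels. Undoing
the $2N$ band moves takes $K^\tau$ to $\widehat L_0^\tau$. Cap off the $N$ pairs
with their annuli, and then cap off the unknot $L_0^\tau$ with a disc. The result
is a connected oriented surface of Euler characteristic $1-2N$.

For $\tau=\tau^e$, proceed differently after the band moves. First cap off with
annuli only the pairs that do not belong to $e$. Next cap off $L_0^\tau$ with a
surface of genus $\gamma_e$ that misses a neighborhood of $L_e^\tau$. What
remains is $2p$ zero-framed parallel copies of an unknot. They form an unlink,
which we cap off with discs. The Euler characteristic is now
$-2N+(1-2\gamma_e)+2p$. So the genus is $N-p+\gamma_e$, which is at most $N-2n$
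by \eqref{eq:p}.
\end{proof}

\section{Signs of knot exteriors}\label{sec:signs}

In this section, $Y$ and $Y_i$ denote arbitrary knot exteriors in $S^3$, and $V$
and $V_i$ their complementary solid tori, with oriented cores. We first make
Definition \ref{def:tau} Legendrian, using the usual formulas for satellites
\cite{Ng}.

\begin{lemma}\label{lem:reembed}
Let $Y_1,\dots,Y_n$ lie in disjoint balls, and let $C$ be a Legendrian knot in
their complement that is homologous in each $V_i$ to the core. Suppose that each
$V_i$ lies concentrically in a standard neighborhood $U_i$ of a Legendrian knot
$\Lambda_i$, and put $\tau_i=tb(\Lambda_i)+1$. Then $C^\tau$ has a Legendrian
representative with invariants
\[tb(C)-\sum_i\tau_i\qquad\text{and}\qquad r(C)-\sum_ir(\Lambda_i).\]
\end{lemma}

\begin{proof}
By (F3), there is a contact embedding $\psi\colon U_1\to S^3$ taking $\Lambda_1$
to the unknot with $tb=-1$ and $r=0$. It preserves contact framings, so it takes
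the slope $\tau_1$ to the zero framing. Thus it realizes the first step of
Definition \ref{def:tau}. As $C$ and $\Lambda_1$ are homologous in $U_1$, the
differences $tb(C)-tb(\Lambda_1)$ and $r(C)-r(\Lambda_1)$ can be computed inside
$U_1$, and $\psi$ preserves them. Hence $\psi(C)$ has invariants $tb(C)-\tau_1$
and $r(C)-r(\Lambda_1)$.

For $i\ge2$, the ball containing $Y_i$ lies in $U_1$, and it contains the
complement of $U_i$. By (F2), the restriction of $\psi$ to this ball extends to
a contactomorphism of $S^3$. So the complement of $\psi(Y_i)$ again lies
concentrically in a standard neighborhood of a Legendrian knot, with the same
invariants as $\Lambda_i$. The winding number of $C$ in $V_i$ is its intersection
number with a disc in that ball, so it too is preserved. The lemma follows by
induction.
\end{proof}

\begin{definition}
Suppose that the core of $V$ has type $P$. We say that $Y$ \emph{sees the sign}
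$\pm$ if $V$ lies concentrically in the interior of a standard neighborhood of a
Legendrian knot of type $P_\pm$, with the orientations of the cores agreeing.
\end{definition}

Seeing a given sign is preserved by small smooth perturbations of $Y$.

\begin{lemma}\label{lem:signs}
Suppose that the core of $V$ has type $P$.
\begin{enumerate}
\item[(1)] $Y$ sees at least one sign.
\item[(2)] If $V$ has a Legendrian core of type $P_\pm$, then $Y$ does not see
$\mp$.
\item[(3)] If $Y$ sees both signs, then $V$ lies concentrically in a standard
neighborhood of a Legendrian knot with $tb=-48$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply (F4) to a slightly larger solid torus. Now suppose that $Y$ sees
$\pm$ and that $C$ is a Legendrian core of $V$. Lemma \ref{lem:reembed}, with
$n=1$, gives a Legendrian unknot with invariants $tb(C)+44$ and $r(C)\mp4$. By
(F1),
\begin{equation}\label{eq:core}
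|r(C)\mp4|\le-45-tb(C).
\end{equation}
This proves (2).

For (3), enlarge $V$ slightly to a concentric solid torus $V'$ with convex
boundary that still lies in the interiors of both standard neighborhoods. A
Legendrian core of $V'$ satisfies \eqref{eq:core} with both signs, so it has
$tb\le-49$. By (F3), the dividing slope of $\partial V'$ is therefore less than
$-48$. The boundary of either standard neighborhood has slope $-45$. By (F3)
again, between the two there is a convex torus with two dividing curves of slope
$-48$, and it bounds the required standard neighborhood.
\end{proof}

\section{\boldmath $g$ is injective on homotopy groups}\label{sec:inj}

We return to the knot $K$ and the exteriors $Y_i$ of section \ref{sec:family}.
Let $\mathscr L'$ be the space of unparametrized oriented Legendrian knots in
$S^3$ that are smoothly isotopic to $K$ and have the invariants \eqref{eq:K}. Put
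\[\mathscr X=\{\,\phi\in\mathrm{Diff}^+(S^3)\mid\phi(K)\in\mathscr L'\,\}.\]
The map $\mathscr X\to\mathscr L'$, $\phi\mapsto\phi(K)$, is a fibration with
fiber $\mathscr G_K$. By Lemma \ref{lem:discrete}, it is injective on $\pi_k$ for
all $k\ge1$.

The knots $K_t$ and the exteriors $Y_{i,t}$ form a family of disjoint embeddings
over the cube. By (F5), there is a continuous family of diffeomorphisms $\phi_t$
with $\phi_t(K)=K_t$ and $\phi_t(Y_i)=Y_{i,t}$. Its restriction to $Z$ is a lift
$\tilde g\colon Z\to\mathscr X$ of $g$. It suffices to show that $\tilde g$ is
injective on homotopy groups. Indeed, the composition $Z\to\mathscr L'$ is then
injective on homotopy groups, and it factors through each of the spaces of
Legendrian knots in Theorem \ref{thm:main}.

\begin{proposition}\label{pro:constraints}
Let $\phi\in\mathscr X$.
\begin{enumerate}
\item[(1)] Some $\phi(Y_i)$ does not see the sign $-$.
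\item[(2)] The set of $i$ for which $\phi(Y_i)$ sees both signs is empty or a
simplex of $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:reembed} to $\phi(K)$ and the $\phi(Y_i)$. The resulting
smooth knot is $K^\tau$, because $\phi$ is an orientation-preserving
diffeomorphism.

Suppose that every $\phi(Y_i)$ sees $-$. Take every $\Lambda_i$ of type $P_-$, so
that $\tau_i=-44$. By \eqref{eq:K}, we get a Legendrian representative of $K^\tau$
with $tb=2N+2-4n$ and $r=3+4n$. Then $tb+r=2N+5$. But (F1) and Lemma
\ref{lem:genus} give $tb+r\le2N-1$. This proves (1).

If (2) fails, then, since $X$ is flag, there is a pair $e=\{i,j\}\in\mathcal E$
such that $\phi(Y_i)$ and $\phi(Y_j)$ both see both signs. By Lemma
\ref{lem:signs}, we can take $\Lambda_i$ and $\Lambda_j$ with $tb=-48$, and the
remaining $\Lambda$'s with $tb=-45$. Then $\tau=\tau^e$, and we get a Legendrian
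representative of $K^\tau$ with
\[tb=(2N+2-48n)+44n+6=2N-4n+8.\]
But (F1) and Lemma \ref{lem:genus} give $tb\le2N-4n-1$.
\end{proof}

Consider the cube complex
\[Q=\big\{\,t\in[-1,1]^n\ \big|\ \{i\mid-1<t_i<1\}
\text{ is empty or a simplex of }X\,\big\}\]
and its vertex $v=(-1,\dots,-1)$. Note that $Z\subset Q\setminus\{v\}$.

\begin{proposition}\label{pro:f}
There is a continuous map $f\colon\mathscr X\to Q\setminus\{v\}$ such that
$f\circ\tilde g$ is homotopic to the inclusion of $Z$.
\end{proposition}

\begin{proof}
Let $\mathscr X_i^\pm$ be the set of $\phi\in\mathscr X$ for which $\phi(Y_i)$
does not see $\mp$. These sets are closed, since seeing a sign is an open
condition. By Lemma \ref{lem:signs}(1), $\mathscr X_i^+$ and $\mathscr X_i^-$ are
disjoint. As $\mathscr X$ is metrizable, there is a continuous function
$f_i\colon\mathscr X\to[-1,1]$ equal to $\pm1$ on $\mathscr X_i^\pm$. Put
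$f=(f_1,\dots,f_n)$.

If $|f_i(\phi)|<1$, then $\phi(Y_i)$ sees both signs. So $f(\phi)\in Q$ by
Proposition \ref{pro:constraints}(2). By Proposition \ref{pro:constraints}(1),
some $f_i(\phi)$ equals $1$, so $f(\phi)\ne v$.

Now let $t\in Z$ with $t_i=\pm1$. Then $\phi_t(Y_i)=Y_i(\pm1)$. By property (c)
of the switch and Lemma \ref{lem:signs}(2), this exterior does not see $\mp$.
Hence $f_i(\tilde g(t))=t_i$. So along the straight segment from $f(\tilde g(t))$
to $t$, every coordinate in which $t$ equals $\pm1$ is constant. The segment
therefore stays in $Q$. It avoids $v$ because some $t_i$ equals $1$. These
segments form the required homotopy.
\end{proof}

\begin{lemma}\label{lem:cat}
The inclusion $Z\to Q\setminus\{v\}$ is injective on $\pi_k$ for all $k\ge1$.
\end{lemma}

\begin{proof}
The link of every vertex of $Q$ is the flag complex $X$. By Gromov's criterion
\cite[chapter II.5]{BH}, the universal cover
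$\pi\colon\widetilde Q\to Q$ is a CAT(0) space. The union of the cubes of $Q$
that contain $v$ is the cone on $Z$ with apex $v$. Lift this cone to
$\widetilde Q$, and let $\tilde v$ and $\widetilde Z$ be the lifts of $v$ and $Z$.

Send each point of $\widetilde Q\setminus\{\tilde v\}$ to the initial direction
of the geodesic that joins $\tilde v$ to it. This is a continuous map to the link
of $\tilde v$. On $\widetilde Z$ it is radial projection, hence a homeomorphism
onto the link. So the inclusion
$\widetilde Z\to\widetilde Q\setminus\pi^{-1}(v)$ has a left inverse. Finally,
$\widetilde Q\setminus\pi^{-1}(v)\to Q\setminus\{v\}$ is a covering map, and is
therefore injective on $\pi_k$ for all $k\ge1$.
\end{proof}

By Proposition \ref{pro:f} and Lemma \ref{lem:cat}, the map $f\circ\tilde g$ is
injective on homotopy groups, and hence so is $\tilde g$. This proves statement
(2), and with it Theorem \ref{thm:main}.

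\end{document}
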